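\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fI}{\mathfrak I}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bc}{\mathbf c}

\begin{document}
\title[Density exponents for quadratic forms]{Density exponents for translation invariant quadratic forms over sets of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an indefinite translation invariant quadratic form in $s$ variables, with off-diagonal rank at least five and height at most $H$. We show that a set of primes up to $X\ge H^{1/c}$ containing no zero of $f$ with distinct coordinates has relative density at most $X^{-c\,\omega(H)/\log H}$. Here $c>0$ and the function $\omega(H)\to\infty$ depend only on $s$. The exponent is nearly optimal, since $\omega(H)$ cannot grow faster than $(\log H)^{1/\lceil\log_2 s\rceil}$. For almost all forms in many variables, we prove that such a set has $O_f(X^{1/2+\varepsilon})$ elements.
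\end{abstract}

\maketitle

\section{Introduction}

Write $[X]=\{1,\ldots,X\}$, and let $r_k(X)$ be the largest size of a subset of $[X]$ with no nonconstant arithmetic progression of length $k$. Roth \cite{Roth} proved that $r_3(X)=o(X)$, and Szemer\'edi \cite{Sz} extended this to every $k$. Green \cite{Green} showed that Roth's theorem remains true relative to the set $\mathcal P$ of primes. Analogues for diagonal equations of higher degree were obtained by Browning and Prendiville \cite{BP} in the integers and by Chow \cite{Chow} in the primes.

This paper concerns the equation
\[
f(\bx)=\bx M\bx^T=0,
\]
where $M=(a_{i,j})$ is a symmetric $s\times s$ integer matrix. The \emph{height} of $f$ is $\max|a_{i,j}|$, and $f$ is \emph{translation invariant} if $(1,\ldots,1)M=\mathbf 0$. The \emph{off-diagonal rank} of $f$ is the largest rank of a submatrix of $M$ whose sets of row and column indices are disjoint. For integers $s\ge10$ and $H\ge2$, let $\F_s(H)$ be the set of indefinite translation invariant forms in $s$ variables with height at most $H$ and off-diagonal rank at least $5$. We call a zero of $f$ \emph{proper} if its coordinates are pairwise distinct.

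The rank condition goes back to Liu's asymptotic formula \cite{Liu} for prime solutions. Keil \cite{Keil,Keil2} showed that a subset of $[X]$ with no proper zero of $f\in\F_s(H)$ has density $O_f((\log X)^{-c})$. For a set $\A\subseteq\mathcal P\cap[X]$ with no proper zero, Zhao \cite{Zhao} proved that
\[
|\A|/\pi(X)\ll_f(\log\log X)^{-1/80}.
\]
Pei, Tan, Zhang and Zhao \cite{PTZZ} obtained a bound of the same shape for generic translation invariant forms in eight variables.

A stronger bound follows from recent work on progressions. If $\bv$ is a proper integer zero of $f$, then so is $(x+dv_1,\ldots,x+dv_s)$ for $d\ne0$. Hence $|\A|\le r_k(X)$ for some $k=k(f)$, an observation attributed to Wooley in \cite{BP}. The quasipolynomial estimate for $r_k(X)$ in the preprint \cite{OAI1} therefore gives
\[
|\A|/\pi(X)\ll_f\exp\big(-(\log X)^{c(f)}\big).
\]
For the related problem of square differences, a power saving with a very small exponent is given in \cite{OAI2}. We use neither of these two results.

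Our aim is to find out how large a power of $X$ can be saved in Zhao's theorem, both for the worst form of a given height and for a typical form. We begin with a bound for all the forms that Zhao considered.

\begin{theorem}\label{thm1}
Let $s\ge10$. There are a constant $c>0$ and a function $\omega(H)\ge1$, both depending only on $s$, such that $\omega(H)\to\infty$ as $H\to\infty$ and the following holds. If $f\in\F_s(H)$, $X\ge H^{1/c}$, and $\A\subseteq\mathcal P\cap[X]$ contains no proper zero of $f$, then
\[
|\A|/\pi(X)\le X^{-c\,\omega(H)/\log H}.
\]
\end{theorem}

No constant here depends on $f$. In particular, every $f\in\F_s(H)$ has a zero in distinct primes of size at most $H^{O_s(1)}$. Theorem \ref{thm1} is a consequence of a lower bound for the number of zeros.

\begin{theorem}\label{thm2}
Let $s\ge10$. There are a constant $C=C(s)$ and a function $\omega$ as above with the following property. Let $f\in\F_s(H)$, $0<\delta\le1$, and
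\[
K=H^{1+\log(1/\delta)/\omega(H)}.
\]
If $X\ge K^C$, then every $\A\subseteq\mathcal P\cap[X]$ with $|\A|\ge\delta\pi(X)$ contains at least $K^{-C}X^{s-2}(\log X)^{-s}$ proper zeros of $f$.
\end{theorem}

For fixed $f$, this has the same order in $X$ as Liu's formula and is polynomial in $\delta$. The next result shows that the exponent in Theorem \ref{thm1} is optimal up to a power of $\log H$ that tends to zero with $1/s$.

\begin{theorem}\label{thm3}
Let $s\ge10$ and $\ell=\lceil\log_2s\rceil$. There is $C=C(s)$ such that, for every $H\ge C$, some $f\in\F_s(H)$ has the following property. For all $X\ge H$ there is a set $\A\subseteq\mathcal P\cap[X]$ containing only zeros with $x_1=\cdots=x_s$, and satisfying
\[
|\A|/\pi(X)\ge X^{-C(\log H)^{1/\ell}/\log H}.
\]
\end{theorem}

Thus no saving $X^{-c(s)}$ holds for all forms. For most forms, however, almost a square root can be saved. A translation invariant form is determined by the free integers $a_{i,j}$ with $i<j$. We measure the density of a set of forms by letting these range over $[-H,H]$, with $H\to\infty$.

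\begin{theorem}\label{thm4}
Let $\varepsilon>0$ and $s\ge s_0(\varepsilon)$. The following holds for all $f$ in a set of translation invariant forms in $s$ variables of lower density at least $1-\varepsilon$. If $\A\subseteq[X]$ contains no proper zero of $f$, then
\[
|\A|\ll_{f,\varepsilon}X^{1/2+\varepsilon}.
\]
\end{theorem}

We do not remove the condition on the off-diagonal rank, and we do not claim that the exponent $1/2$ is optimal. Our function $\omega$ grows extremely slowly, so a gap remains between Theorems \ref{thm1} and \ref{thm3}.

The proofs use only upper bounds for the mass of a set on progressions. For a probability measure $\nu$ on $[N]$, an integer $q\ge1$ and a real $L\ge1$, put
\[
\|\nu\|_{q,L}=qL\,\sup_{b,J}\ \nu\big(\{x\in J:\ x\equiv b\ (\mathrm{mod}\ q)\}\big),
\]
where $J$ runs over half-open intervals of length $N/L$. Note that $\|\nu\|_{q,L}\le\|\nu\|_{q',L}$ when $q\mid q'$. The main step towards Theorem \ref{thm2} is as follows.

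\begin{proposition}\label{prop}
There is $C_1=C_1(s)$ with the following property. Let $R\ge2$, let $H$ be sufficiently large in terms of $s$ and $R$, and let $f\in\F_s(H)$. Then there is a positive integer $W\le H^{C_1}$ for which the following holds, where $q^\flat$ denotes the largest divisor of $q$ coprime to $W$. Suppose that $N\ge H^{C_1}$, and that a probability measure $\nu$ on $[N]$ satisfies
\begin{align}
\|\nu\|_{q,L}&\le R\,(q^\flat)^{1/100}&&(qL\le H^{C_1}),\label{hyp1}\\
\|\nu\|_{q,L}&\le R\,(qL)^{1/50}&&(qL\le6HN).\label{hyp2}
\end{align}
Then
\[
\sum_{f(\bx)=0}\nu(x_1)\cdots\nu(x_s)\ge H^{-C_1}N^{-2}.
\]
\end{proposition}

It is essential that $C_1$ does not depend on $R$. The difficulty is that the product of local densities may be as small as a negative power of $H$. We cannot fix the residues to all moduli up to a power of $H$, as their least common multiple is too large. Instead we fix the residues to a modulus of size $H^{O(1)}$, and estimate the remaining terms \emph{relative to} the local densities.

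Several ingredients are borrowed. The bilinear use of an off-diagonal block follows \cite{Liu,Keil,Green8}, and the $W$-trick is from \cite{Green}. The main term is bounded below by the theorem of Furstenberg and Katznelson \cite{FK} and the averaging of Varnavides \cite{Var}. The measure $\nu$ comes from an extremal choice of progression, which is a familiar way of performing Roth's density increment in one step. The example in Theorem \ref{thm3} adapts the digit constructions of Ruzsa \cite{Ruzsa} and of Fraser, Shmerkin and Yavicoli \cite{FSY}.

\vskip3mm

Section 2 contains a bilinear estimate and some facts about local densities. Proposition \ref{prop} is proved in Section 3, and Theorems \ref{thm1} and \ref{thm2} in Section 4. Sections 5 and 6 treat Theorems \ref{thm3} and \ref{thm4}.

\vskip3mm

We put $e(z)=e^{2\pi iz}$, and write $\phi$ for Euler's function and $v_p$ for the $p$-adic valuation. Bold letters are row vectors, with $\mathbf 1=(1,\ldots,1)$, and $|\bx|$ is the Euclidean norm. The operator and Frobenius norms of a matrix are $\|\cdot\|$ and $\|\cdot\|_F$. In Sections 2--5, implied constants depend only on $s$ unless indicated otherwise.

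\section{Preparations}

Let $x_1,\ldots,x_s$ be independent random variables with laws $\nu_1,\ldots,\nu_s$ on $[N]$, and put $S(\alpha)=\E\,e(\alpha f(\bx))$. Then $\PP(f(\bx)=0)=\int_0^1S(\alpha)\,d\alpha$. We always use the Farey dissection of order $N$. The arc about a reduced fraction $a/q$ consists of points $a/q+\beta$ with $|\beta|\le1/(qN)$, and includes all those with $|\beta|<1/(2qN)$.

\begin{lemma}\label{bilinear}
Let $M_0$ be an $r\times m$ submatrix of $M$ of rank $r$, whose row and column indices form disjoint sets with union $\mathcal I$. Suppose that its $r$ singular values lie in $[\sigma/\kappa,\sigma]$, and let $\Delta$ be the greatest common divisor of its $r\times r$ minors. Let $\alpha=a/q+\beta$ with $(a,q)=1$, and put $q_*=q/(q,2)$ and $L=1+\sigma N^2|\beta|$. Then, with an absolute constant $C_0$,
\begin{align}
|S(\alpha)|^2&\le C_0^m\kappa^r\Delta\,(qL)^{-r}\prod_{i\in\mathcal I}\|\nu_i\|_{q,L},\label{bil1}\\
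|S(\alpha)|^2&\le e^{8\pi m(L-1)}(\Delta,q_*^r)\,q_*^{-r}\prod_{i\in\mathcal I}\|\nu_i\|_{q_*,1}.\label{bil2}
\end{align}
\end{lemma}

\begin{proof}
Write $2a/q=a_*/q_*$ and $\lambda=2N^2\beta$. Fix the variables outside $\mathcal I$, and call the row and column variables $\bx$ and $\by$. It suffices to estimate
\begin{equation}\label{bilform}
\E\,g(\bx)h(\by)\,k_1(\bx,\by)\,k_2(\bx/N,\by/N),
\end{equation}
where $|g|,|h|\le1$ and
\[
k_1(\bx,\by)=e(a_*\bx M_0\by^T/q_*),\qquad k_2(\bu,\bw)=e(\lambda\bu M_0\bw^T).
\]

Regard $k_1$ as a kernel on $(\Z/q_*\Z)^r\times(\Z/q_*\Z)^m$, with uniform probability measures. By Parseval's identity and Cauchy's inequality, its squared $L^2$ operator norm is at most the reciprocal of the size of the image of $M_0$ modulo $q_*$. The index of this image divides both $\Delta$ and $q_*^r$. Thus
\[
\|k_1\|^2\le(\Delta,q_*^r)\,q_*^{-r}.
\]

Regard $k_2$ as a kernel on $[0,2]^r\times[0,2]^m$, with Lebesgue measure. Trivially $\|k_2\|^2\le2^{r+m}$. In suitable orthonormal coordinates its phase is $\lambda\sum_{i\le r}\sigma_iu_iw_i$, where the $\sigma_i$ are the singular values. Every affine section of $[0,2]^m$ has volume at most $e^{\pi m}$, because $e^{\pi m-\pi|\bw-\mathbf 1|^2}\ge1$ on this cube. Plancherel's theorem in the first $r$ coordinates and Cauchy's inequality in the others give $\|k_2\|^2\le e^{\pi m}\prod_i|\lambda\sigma_i|^{-1}$. Together these bounds show that
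\[
\|k_2\|^2\le e^{\pi m}(2\kappa/L)^r.
\]

Now put $\bu=\bx/N+\boldsymbol\xi$ and $\bw=\by/N+\boldsymbol\eta$, where the coordinates of $\boldsymbol\xi$ and $\boldsymbol\eta$ are further independent variables, uniform on $[0,1/L)$. The pair $(x_i\bmod q_*,u_i)$ has density at most $\|\nu_i\|_{q,L}$, and similarly for the column variables. Moreover,
\[
k_2(\bx/N,\by/N)=k_2(\bu,\bw)\sum_{n\ge0}\frac{(-2\pi i)^n}{n!}\langle\mathbf a^{\otimes n},\mathbf b^{\otimes n}\rangle,
\]
where
\[
\mathbf a=(L\boldsymbol\xi,\ \bx/N),\qquad\mathbf b=\lambda L^{-1}(\bw M_0^T,\ L\boldsymbol\eta M_0^T).
\]
We have $|\mathbf a|\le\sqrt{2r}$ and $|\mathbf b|\le2\sqrt{5m}$, and the product of these bounds is less than $7m$.

Insert this expansion in \eqref{bilform}, and condition on $(\bx\bmod q_*,\bu)$ and $(\by\bmod q_*,\bw)$. An $L^2$ operator has the same norm on functions with values in a Hilbert space, and a probability density bounded by $D$ has squared $L^2$ norm at most $D$. Hence \eqref{bilform} has modulus at most
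\[
e^{14\pi m}\|k_1\|\,\|k_2\|\prod_{i\in\mathcal I}\|\nu_i\|_{q,L}^{1/2}.
\]
This proves \eqref{bil1}. For \eqref{bil2}, expand $k_2(\bx/N,\by/N)$ itself in the same way, using the vectors $\bx/N$ and $\lambda\by M_0^T/N$, and condition only on the residues. The series now costs a factor $e^{2\pi|\lambda|\sigma m}=e^{4\pi m(L-1)}$.
\end{proof}

When $f$ has height at most $H$ and $M_0$ is invertible with $r=m\le5$, we take $\sigma=5H$ and $\kappa=\sigma^5$. Then $\Delta\le\sigma^5$, and $qL\le6HN$ on every Farey arc.

\begin{lemma}\label{improper}
A form $f\in\F_s(H)$ has at most $H^{O(1)}N^{s-5/2}$ zeros in $[N]^s$ that are not proper.
\end{lemma}

\begin{proof}
Fix $i\ne j$ and the common value of $x_i$ and $x_j$, and let the other variables be uniform on $[N]$. There is an invertible off-diagonal $3\times3$ block avoiding the indices $i$ and $j$. The uniform measure has $\|\nu\|_{q,L}\le1+qL/N$, so \eqref{bil1} gives $|S(\alpha)|\le H^{O(1)}(qL)^{-3/2}$ on the Farey arcs. The integral of this is at most $H^{O(1)}N^{-3/2}$. Multiplying by $N^{s-2}$ and summing over $i,j,x_i$ gives the result.
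\end{proof}

We next define
\[
\fS(q)=q^{1-s}\big|\{\bc\bmod q:\ q\mid f(\bc)\}\big|,\qquad I(\lambda)=\int_{[0,1]^s}e(\lambda f(\bu))\,d\bu.
\]
The function $\fS$ is multiplicative. For $f\in\F_s(H)$, Plancherel's theorem applied to an invertible off-diagonal $5\times5$ block gives $I(\lambda)\ll(1+|\lambda|)^{-5/2}$. Put $\fI=\int_\R I(\lambda)\,d\lambda$. By Fourier inversion, if $\bu$ is uniform on $[0,1]^s$, then
\begin{equation}\label{density}
f(\bu)\text{ has a density whose value at $t$ is }\fI+O(|t|).
\end{equation}

\begin{lemma}\label{local}
Let $f\in\F_s(H)$. Then $\fI\ge H^{-O(1)}$. There is also a positive integer $g\le H^{O(1)}$ such that $\fS(p^j)\ge p^{-3sh}$ for all primes $p$ and all integers $j\ge1$ and $h\ge\max(1,v_p(g))$.
\end{lemma}

\begin{proof}
Choose a nonsingular principal submatrix of $M$ of order $\operatorname{rank}M\ge5$. Its coordinate subspace is complementary to the kernel of $M$, so the corresponding form is indefinite. By Meyer's theorem it has a nonzero integer zero. Cassels \cite{Cas} proved that an isotropic integral form in $n$ variables of height at most $H$ has a nonzero integer zero of size $O_n(H^{(n-1)/2})$. We thus obtain $\bz\in\Z^s$ with
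\[
f(\bz)=0,\qquad\bz M\ne\mathbf 0,\qquad|\bz|\le H^{O(1)}.
\]
We shall use the identity $f(\bx+t\bz)=f(\bx)+2t\,\bz M\bx^T$.

Put $\bz_0=\bz/|\bz|$, $\eta=|\bz_0M|$ and $\rho=\eta/(8sH)$. Then $H^{-O(1)}\le\eta\le sH$, and $\bz_0M$ is orthogonal to $\bz_0$. The vectors $\bu\perp\bz_0$ with $|\bu|\le\rho$ and $\bz_0M\bu^T\ge\eta\rho/2$ therefore have $(s-1)$-dimensional volume $\gg\rho^{s-1}$. For each of them $|f(\bu)|\le\eta\rho/8$. So the function $t\mapsto f(\bu+t\bz_0)$, whose slope lies in $[\eta\rho,2\eta\rho]$, vanishes at some $|t|\le1/8$. After translation by $\frac12\mathbf 1$ these zeros lie inside the unit cube. Hence $\fI\gg\rho^{s-2}/\eta\ge H^{-O(1)}$.

Let $g$ be the modulus of a nonzero coordinate of $2\bz M$, say the $i$th, and let $\mathbf e_i$ be the $i$th unit vector. Suppose that $\bx\in\Z_p^s$ is congruent to $p^h\mathbf e_i$ modulo $p^{3h}$. Then
\[
v_p(2\bz M\bx^T)\le2h\le v_p(f(\bx)),
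\]
so $f(\bx+t\bz)=0$ for some $t\in\Z_p$. Thus at least $p^{js-3sh}$ residue vectors modulo $p^j$ differ from a zero by one of the at most $p^j$ multiples of $\bz$. This gives the bound for $\fS(p^j)$.
\end{proof}

Let $G_d=(\Z/d\Z)\times\R$, equipped with the product of uniform probability measure and Lebesgue measure.

\begin{lemma}\label{varn}
For every $R\ge2$ there is an integer $T=T(s,R)$ with the following property. Let $d\ge1$, and let $F:G_d\to[0,R]$ be a probability density supported on $(\Z/d\Z)\times[0,1]$. If $v_1,\ldots,v_s\in G_d$ have real coordinates in $[0,1/(sT)]$, then
\[
\sum_{h=1}^T\int_{G_d}\prod_{i=1}^sF(y+hv_i)\,dy\ge\frac1{4R(2T)^s}.
\]
\end{lemma}

\begin{proof}
By the multidimensional Szemer\'edi theorem \cite{FK}, we can choose $T$ so that every subset of $[T]^s$ of density at least $1/(12R)$ contains points $\mathbf t,\mathbf t+h\mathbf e_1,\ldots,\mathbf t+h\mathbf e_s$ with $h\ge1$.

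The set $E=\{F\ge1/2\}$ has measure at least $1/(2R)$. Put
\[
E_y=\Big\{\mathbf t\in[T]^s:\ y+\sum_it_iv_i\in E\Big\}.
\]
Then $\int|E_y|\,dy\ge T^s/(2R)$, and $E_y$ is empty unless the real coordinate of $y$ lies in $[-1,1]$. Hence $|E_y|\ge T^s/(12R)$ on a set of measure at least $1/(4R)$. It follows that
\[
\sum_{\mathbf t\in[T]^s}\sum_{h=1}^T\int_{G_d}\prod_{i=1}^s1_E\Big(y+\sum_jt_jv_j+hv_i\Big)dy\ge\frac1{4R}.
\]
The integral does not depend on $\mathbf t$, and $1_E\le2F$.
\end{proof}

\section{Proof of Proposition \ref{prop}}

Fix an invertible off-diagonal $5\times5$ block $M_0$, put $\Delta=|\det M_0|$, and take $g$ from Lemma \ref{local}. Let $Q$ be an integer, to be chosen at the end in terms of $s$ and $R$ only. We assume that $H\ge\max(R,Q!)$, and put
\[
W=Q!\,\Delta g,\qquad q_0=W^{20s}.
\]
By Lemma \ref{local} with $h=v_p(W)$, we have
\begin{equation}\label{unitary}
\fS(d')\ge(d')^{-3/20}\qquad\text{whenever }d'\mid q_0\text{ and }(d',q_0/d')=1.
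\end{equation}
Consequently there is $C_2=C_2(s)$ such that
\[
q_0\le H^{C_2},\qquad\fI\ge H^{-C_2},\qquad\fS(q_0)\fI\ge H^{-C_2}.
\]
Let $Z=H^{C_3}$, where $C_3$ is a large integer depending only on $s$, and let $L_0=q_0Z^6$. We choose $C_1=2C_2+7C_3$, so that $q_0ZL_0\le H^{C_1}\le N$. All the $x_i$ now have law $\nu$.

The \emph{rough part} of $q$ is the product of those prime powers $p^j\,\|\,q$ that do not divide $q_0$. We call $n$ \emph{rough} if it equals its rough part. For rough $n$, let $d=d(n)$ be the largest divisor of $q_0$ coprime to $n$. We need three elementary facts. First, $q_0/d$ divides $n$. Secondly, $n=1$ or $n>Q$. Thirdly, the fractions modulo $1$ whose reduced denominator has rough part $n$ are represented exactly once by $b/d+a/n$, with $b$ modulo $d$ and $a$ a reduced residue modulo $n$.

Introduce the nonnegative weight
\[
\Psi(\bu)=\int_{-Z}^Z\Big(1-\frac{|\lambda|}Z\Big)e(\lambda f(\bu))\,d\lambda=Z\Big(\frac{\sin\pi Zf(\bu)}{\pi Zf(\bu)}\Big)^2.
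\]
The decay of $I(\lambda)$ shows that
\begin{equation}\label{intPsi}
\int_{[0,1]^s}\Psi(\bu)\,d\bu=\fI+O(1/Z)\le2\fI.
\end{equation}
Divide $(0,1]$ into $L_0$ equal half-open intervals. Independently for each $i$, choose $u_i$ uniformly from the interval containing $x_i/N$. For rough $n$, define
\[
\mathcal M(n)=\sum_{\substack{a=1\\(a,n)=1}}^n\E\Big(d\,1_{d\mid f(\bx)}\,\Psi(\bu)\,e\big(af(\bx)/n\big)\Big),\qquad d=d(n).
\]

\begin{lemma}\label{step1}
If $C_3$ is sufficiently large in terms of $s$, then
\[
\Big|N^2\,\PP(f(\bx)=0)-\sum_{n\le Z,\ n\ \mathrm{rough}}\mathcal M(n)\Big|\le H^{-C_2-1}.
\]
\end{lemma}

\begin{proof}
By \eqref{bil1} and \eqref{hyp2}, on the Farey arcs we have
\[
|S(a/q+\lambda/N^2)|\le H^{O(1)}\big(q(1+|\lambda|)\big)^{-12/5}.
\]
In $N^2\int_0^1S(\alpha)\,d\alpha$, discard the arcs for which the rough part of $q$ exceeds $Z$. They have $q>Z$, so they contribute at most $H^{O(1)}Z^{-2/5}$. The other arcs have $q\le q_0Z$, and so contain the range $|\lambda|\le Z$. Inserting the weight $\max(0,1-|\lambda|/Z)$ on them costs at most
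\[
H^{O(1)}\sum_{q\ge1}q^{-7/5}\int_\R\frac{|\lambda|}Z(1+|\lambda|)^{-12/5}d\lambda\le H^{O(1)}Z^{-1}.
\]
After summing over $b$ modulo $d$, we are left with $\sum\mathcal M(n)$, except that $\Psi(\bx/N)$ appears in place of $\Psi(\bu)$. These two weights differ by $O(HZ^2/L_0)$. Replacing one by the other costs $O(q_0HZ^4/L_0)=O(HZ^{-2})$ in total. None of the exponents $O(1)$ depends on $C_3$, and the lemma follows.
\end{proof}

For $d\mid q_0$, let $F_d$ be the density of $(x_i\bmod d,u_i)$ on $G_d$. By \eqref{hyp1}, we have $F_d\le\|\nu\|_{d,L_0}\le R$.

\begin{lemma}\label{step2}
For rough $n\le Z$, we have $\mathcal M(n)\ll R^sn^{-5/4}\fS(q_0)\fI$.
\end{lemma}

\begin{proof}
Condition on $\bu$ and on $\bc=\bx\bmod d$. The $x_i$ remain independent. Since $(d,n)=1$, their conditional laws $\nu_i$ satisfy
\[
\|\nu_i\|_{n,1}\le\frac{\|\nu\|_{dn,L_0}}{F_d(c_i,u_i)}\le\frac{Rn^{1/100}}{F_d(c_i,u_i)}.
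\]
As $\Delta\mid W$, we also have $(\Delta,n^5)\le(q_0/d)^{1/(20s)}\le n^{1/200}$. Apply \eqref{bil2} with $\beta=0$, and use $F_d\le R$. This gives
\[
\Big|\E\big(e(af(\bx)/n)\,\big|\,\bc,\bu\big)\Big|\prod_{i=1}^sF_d(c_i,u_i)\ll R^sn^{-5/2+1/20+1/400}.
\]
Multiply by $d\,1_{d\mid f(\bc)}\Psi(\bu)$, integrate over $(\Z/d\Z)^s\times[0,1]^s$, and sum over $a$. By \eqref{intPsi},
\[
\mathcal M(n)\ll R^sn^{-3/2+1/20+1/400}\fS(d)\fI.
\]
Finally, \eqref{unitary} gives $\fS(d)=\fS(q_0)/\fS(q_0/d)\le n^{3/20}\fS(q_0)$.
\end{proof}

\begin{lemma}\label{step3}
We have $\mathcal M(1)\ge c_1\fS(q_0)\fI$, where $c_1>0$ depends only on $s$ and $R$, and not on $Q$.
\end{lemma}

\begin{proof}
Write $G=G_{q_0}$ and $F=F_{q_0}$, and take $T$ from Lemma \ref{varn}. Let $V$ be the set of $(\bc,\bu)\in G^s$ with
\[
q_0\mid f(\bc),\qquad\bu\in[0,1/(sT)]^s,\qquad|f(\bu)|\le1/(2ZT^2).
\]
By homogeneity and \eqref{density}, its measure satisfies $|V|\gg_{s,R}\fS(q_0)\fI/(q_0Z)$. Let $V'$ be the set of $(\bc,\bu)\in G^s$ with $q_0\mid f(\bc)$ and $|f(\bu)|\le1/(2Z)$. Since $\Psi\ge4Z/\pi^2$ on $V'$,
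\[
\mathcal M(1)\gg q_0Z\int_{V'}\prod_{i=1}^sF(v_i)\,d\bv.
\]

For $y\in G$ and $1\le h\le T$, translation invariance shows that $\bv\mapsto y\mathbf 1+h\bv$ maps $V$ into $V'$. This map is at most $h^s$-to-one in $\bc$ and has Jacobian $h^s$ in $\bu$. Therefore
\[
\int_V\prod_{i=1}^sF(y+hv_i)\,d\bv\le\int_{V'}\prod_{i=1}^sF(v_i)\,d\bv.
\]
The left side vanishes unless the real coordinate of $y$ lies in $[-1,1]$. Integrate over these $y$, sum over $h$, and apply Lemma \ref{varn}. We find that the right side is $\gg_{s,R}|V|$, as required.
\end{proof}

\noindent{\it Proof of Proposition \ref{prop}}. By Lemma \ref{step2}, the rough $n$ with $1<n\le Z$ contribute $O(R^sQ^{-1/4}\fS(q_0)\fI)$. Choose $Q$ so that this is at most $\frac12c_1\fS(q_0)\fI$. If also $H\ge4/c_1$, then Lemmas \ref{step1} and \ref{step3} give
\[
N^2\,\PP(f(\bx)=0)\ge\tfrac12c_1H^{-C_2}-H^{-C_2-1}\ge H^{-C_2-1}\ge H^{-C_1}.
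\]
This proves the proposition.\qed

\section{The density increment: proofs of Theorems \ref{thm1} and \ref{thm2}}

\noindent{\it Proof of Theorem \ref{thm2}}. Let $B\ge1$ be an integer. We prove the theorem with $B$ in place of $\omega(H)$ for all $H\ge H_0(s,B)$, with $C$ independent of $B$. This suffices. Indeed, we may take $H_0$ strictly increasing in $B$, and put $\omega(H)=B$ for $H_0(s,B)\le H<H_0(s,B+1)$. For $H<H_0(s,1)$ we put $\omega(H)=1$, apply the result with height $H_0(s,1)$, and enlarge $C$.

Choose an absolute constant $C'\ge2$ with $2n/\phi(n)\le C'n^{1/100}$ for all $n$, and put
\[
\gamma=B/\log H,\qquad R=C'e^{BC_1}.
\]
Let $H$ be so large that $\gamma\le1/100$ and Proposition \ref{prop} applies, and let $W$ be the integer it provides. Note that $K=H\delta^{-1/\gamma}\ge H/\delta$. By taking $C$ large in terms of $s$, we can make each of $K$, $W$ and $\log X$ smaller than any prescribed positive power of $X$.

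Consider arithmetic progressions $P\subseteq[X]$, each with a specified common difference $q_P$ divisible by $W$. Define
\[
n(P)=\max(|P|,X^{1/2}),\qquad D(P)=\frac{\phi(q_P)}{q_P}\cdot\frac{|\A\cap P|\log X}{n(P)}.
\]
The Brun--Titchmarsh inequality \cite[Theorem 2]{MV} says that a residue class modulo $q$ contains at most $2y/(\phi(q)\log(y/q))$ primes in an interval $(x,x+y]$ with $y>q$. Thus $D(P)\le4$ for all $P$. On the other hand, $\pi(X)\ge X/\log X$ for large $X$, and fewer than $W$ primes divide $W$. So some reduced residue class modulo $W$ gives a progression $P_1$ with $D(P_1)\ge\delta/4$ and $n(P_1)\ge X/(2W)$.

Choose $P$ to maximize $D(P)n(P)^\gamma$, and put $N=n(P)$. Comparison with $P_1$ gives
\begin{equation}\label{Nlarge}
N\ge\frac X{2W}\Big(\frac\delta{16}\Big)^{1/\gamma}\ge XK^{-C_1-4}\ge X^{3/4}.
\end{equation}
In particular $N=|P|\le2X/W$. The same comparison now gives $D(P)\ge\delta/16$, whence
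\begin{equation}\label{Alarge}
|\A\cap P|\ge\frac{\delta N}{16\log X}.
\end{equation}
Write $P=\{b+q_Px:x\in[N]\}$, and let $\nu$ be the uniform probability measure on those $x\in[N]$ with $b+q_Px\in\A$.

Suppose that $qL\le X^{1/4}$. A residue class modulo $q$ in an interval of length $N/L$ corresponds to a progression $P'\subseteq P$ with difference $qq_P$ and $n(P')\le2N/(qL)$. By the maximality of $P$,
\[
\frac{|\A\cap P'|}{|\A\cap P|}\le\frac{q\,\phi(q_P)}{\phi(qq_P)}\Big(\frac2{qL}\Big)^{1-\gamma}.
\]
Since $W\mid q_P$, we deduce that
\[
\|\nu\|_{q,L}\le2(qL)^\gamma\frac{q^\flat}{\phi(q^\flat)}\le C'(qL)^\gamma(q^\flat)^{1/100}.
\]
This proves \eqref{hyp1}, and also \eqref{hyp2} for $qL\le X^{1/4}$. If $X^{1/4}<qL\le6HN$, then \eqref{Alarge} gives
\[
\|\nu\|_{q,L}\le\frac{N+qL}{|\A\cap P|}\le\frac{112H\log X}\delta\le X^{1/200}\le(qL)^{1/50}.
\]

We may therefore apply Proposition \ref{prop}. Since $f(b\mathbf 1+q_P\bx)=q_P^2f(\bx)$, the set $\A\cap P$ contains at least
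\[
H^{-C_1}N^{s-2}\Big(\frac\delta{16\log X}\Big)^s
\]
zeros of $f$. By Lemma \ref{improper} and \eqref{Nlarge}, at least half of them are proper when $C$ is large. The theorem follows from \eqref{Nlarge} and $K\ge H/\delta$.\qed

\vskip3mm

\noindent{\it Proof of Theorem \ref{thm1}}. Take $c=1/(2C)$ and $\delta=|\A|/\pi(X)$, which we may assume to be positive. As there is no proper zero, Theorem \ref{thm2} gives
\[
X<K^C\le X^{1/2}\delta^{-C(\log H)/\omega(H)}.
\]
Rearranging proves the theorem.\qed

\section{A digit construction: proof of Theorem \ref{thm3}}

Let $n=\lfloor\sqrt H/16\rfloor$, and put
\[
f(\bx)=36n^2\sum_{i=1}^{s-2}(x_i-2x_{i+1}+x_{i+2})^2-\sum_{i=1}^5(x_i-x_{i+5})^2.
\]
This form is translation invariant and has height at most $216n^2+1\le H$. It is positive at $(1,0,\ldots,0)$ and negative at $(1,2,\ldots,s)$. The block $(a_{i,j+5})_{1\le i,j\le5}$ is triangular with diagonal entries $1$. Thus $f\in\F_s(H)$. Every zero of $f$ satisfies
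\begin{equation}\label{nearAP}
|x_i-2x_{i+1}+x_{i+2}|\le\frac1{2n}\max_{j,k}|x_j-x_k|\qquad(1\le i\le s-2).
\end{equation}

Choose $E\subseteq\{0,\ldots,n-1\}$ of size $r_s(n)$ with no nonconstant progression of length $s$. Put $b=4n$ and $J=\lceil\log X/\log b\rceil$. Let $\mathcal S$ be the set of integers $\sum_{0\le j<J}d_jb^j$ with all $d_j\in E$.

Suppose that $\bx\in\mathcal S^s$ is a nonconstant zero of $f$. Let $j$ be the highest position at which the digits of the $x_i$ do not all agree. Then $x_i=y+b^j(t_i+\eta_i)$ for some $y$, where the $t_i\in E$ are not all equal and $0\le\eta_i<1/4$. The $x_i$ differ by at most $nb^j$, so \eqref{nearAP} gives $|t_i-2t_{i+1}+t_{i+2}|<1$. Hence the $t_i$ form a nonconstant progression, which is impossible.

Thus every translate of $\mathcal S$ contains only constant zeros. At most $2b^J$ translates meet $[X]$, and each prime lies in exactly $|\mathcal S|$ translates. One of them therefore meets $\mathcal P\cap[X]$ in a set $\A$ with
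\begin{equation}\label{lower}
\frac{|\A|}{\pi(X)}\ge\frac12\Big(\frac{r_s(n)}{4n}\Big)^J.
\end{equation}
Rankin \cite{Rankin} proved that $r_s(n)\ge n\exp(-O((\log n)^{1/\ell}))$. Since $J\ll\log X/\log H$ for $X\ge H$, the theorem follows.\qed

\vskip3mm

Together with \eqref{lower}, Theorem \ref{thm1} implies that $r_s(n)=o(n)$. Some form of Szemer\'edi's theorem is therefore unavoidable in proving that $\omega(H)\to\infty$.

\section{Almost all forms: proof of Theorem \ref{thm4}}

In this section, implied constants depend only on $\varepsilon$ unless indicated otherwise. We may assume that $\varepsilon<1/10$. Put
\[
\theta=\tfrac12+\varepsilon,\qquad r=\lfloor s/3\rfloor,\qquad m=\lfloor(1+\varepsilon)r\rfloor,
\]
and note that
\begin{equation}\label{exponent}
(1-\theta)(r+m)-r\le-\varepsilon r.
\end{equation}
Let $M_0=(a_{i,r+j})_{i\le r,\,j\le m}$, and let $U$ be the strictly lower triangular part of $M$. Let $B=B(\varepsilon)$ be large. We call a translation invariant form \emph{regular} if the following conditions hold for some $H\ge1$, with $\sigma=H\sqrt s$.

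\begin{enumerate}
\item[(i)] The $r\times r$ minors of $M_0$ have greatest common divisor $1$.
\item[(ii)] The singular values of $M_0$ lie in $[\sigma/B,\sigma]$.
\item[(iii)] Both $|\operatorname{tr}M|$ and $\|M\|_F$ are at most $BsH$.
\item[(iv)] Both $\|U\|$ and $\max_i|a_{i,i}|$ are at most $s^{4/5}H$.
\item[(v)] At least $s/4$ of the $a_{i,i}$ are odd.
\end{enumerate}

\begin{lemma}\label{regular}
If $B$ and $s$ are large in terms of $\varepsilon$, then the regular forms have lower density at least $1-\varepsilon$.
\end{lemma}

\begin{proof}
Choose the integers $a_{i,j}$ with $i<j$ independently and uniformly from $[-H,H]$. We let $H\to\infty$ first, and then $s\to\infty$.

By \cite{MRW}, condition (i) has density $\prod_{j=m-r+1}^m\zeta(j)^{-1}$, which tends to $1$. The entries of $M_0/H$ converge in law to independent uniform variables on $[-1,1]$. For such a matrix, the theorem of Bai and Yin \cite{BY} says that the extreme singular values are $(\sqrt m\pm\sqrt r)/\sqrt3+o(\sqrt s)$ with probability tending to $1$. This gives (ii).

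Since $a_{i,i}=-\sum_{j\ne i}a_{i,j}$, direct expansion gives
\[
\E\big((\operatorname{tr}M)^2+\|M\|_F^2\big)\le4s^2H^2,\qquad\E\Big(\|U^TU\|_F^2+\sum_ia_{i,i}^4\Big)\ll s^3H^4.
\]
By Markov's inequality, (iii) fails with probability at most $4B^{-2}$, and (iv) with probability $O(s^{-1/5})$. Finally, the terms $a_{i,s}$ make the parities of $a_{1,1},\ldots,a_{s-1,s-1}$ independent and uniform in the limit. This gives (v).
\end{proof}

We shall work with probability measures $\nu$ on $[N]$ such that
\begin{equation}\label{frost}
\nu(P)\le(|P|/N)^\theta\quad\text{for every arithmetic progression }P\subseteq[N].
\end{equation}
This implies that
\begin{equation}\label{frost2}
\|\nu\|_{q,L}\le(qL)^{1-\theta}(1+qL/N).
\end{equation}
Write $\widehat\nu(\alpha)=\sum_x\nu(x)e(\alpha x)$.

\begin{lemma}\label{fourier}
Suppose that $\nu$ satisfies \eqref{frost}. Let $b\in\Z$, $q\ge1$ and $\tau\in\R$, and suppose that $N\ge108q^2(1+|\tau|)^2$. Then $\nu$ has variance $\gg N^2$, and
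\[
1-|\widehat\nu(b/q+\tau/N)|^2\gg\tau^2q^{-5}(1+|\tau|)^{-5}.
\]
\end{lemma}

\begin{proof}
Put $n=\lceil2+2|\tau|\rceil$ and $\eta=1/(12q^2n^2)$, so that $\eta N\ge1$. Divide $(0,N]$ into $n$ equal intervals, and divide each into residue classes modulo $q$. Two independent samples $x,x'$ from $\nu$ lie in the same cell with probability at least $1/(qn)$. By \eqref{frost},
\[
\PP(|x-x'|\le\eta N)\le(3\eta)^{1/2}=1/(2qn).
\]
So with probability at least $1/(2qn)$ we have $q\mid x-x'$ and $\eta<|x-x'|/N\le1/n$. Taking $q=1$ and $\tau=0$ gives the bound for the variance. The other bound follows from $1-|\widehat\nu(\alpha)|^2=\E(1-\cos2\pi\alpha(x-x'))$, since $1-\cos2\pi z\ge8z^2$ for $|z|\le1/2$.
\end{proof}

The next lemma rests on a local limit theorem for $f(\bx)$.

\begin{lemma}\label{llt}
Let $s\ge s_0(\varepsilon)$ and let $f$ be regular. If $N$ is large in terms of $f$ and $\varepsilon$, and $x_1,\ldots,x_s$ are independent with a common law $\nu$ satisfying \eqref{frost}, then $\PP(f(\bx)=0)\gg_fN^{-2}$.
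\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence of regular forms with $s\to\infty$, together with measures $\nu$, such that
\begin{equation}\label{contra}
sHN^2\,\PP(f(\bx)=0)\to0.
\end{equation}
Here $N$ may be taken as large as we please in terms of $f$ and $H$. Put
\[
Y=\frac{f(\bx)}{sHN^2},\qquad S_{a/q}(t)=S\Big(\frac aq+\frac t{sHN^2}\Big)=\E\,e\big(af(\bx)/q+tY\big).
\]
The left side of \eqref{contra} is the sum of the integrals $\int S_{a/q}(t)\,dt$ over the Farey arcs. In Lemma \ref{bilinear} we now have $L=1+|t|/\sqrt s$.

\vskip2mm
\noindent{\it Large values of $qL$.} For $qL\le N$, conditions (i) and (ii), together with \eqref{bil1}, \eqref{exponent} and \eqref{frost2}, give
\[
|S_{a/q}(t)|\le e^{O(s)}(qL)^{-\varepsilon r/2}.
\]
Hence there is $K_0=K_0(\varepsilon)\ge2$ such that, for large $s$, we have $|S_{a/q}(t)|\le2^{-s}(qL)^{-3}$ when $K_0<qL\le N$. This range contributes $O(2^{-s}\sqrt s)$. On the Farey arcs $qL\le(1+\sigma)N$, so for $qL>N$ the same argument gives $S_{a/q}(t)\ll_{f,H}N^{-1}(qL)^{-3}$. This range contributes $o(1)$ if $N$ is large enough. It remains to treat $qL\le K_0$, where $q\le K_0$ and $|t|\le K_0\sqrt s$.

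\vskip2mm
\noindent{\it A dominating function.} We claim that in this range, for some $c=c(\varepsilon)>0$,
\begin{equation}\label{dominate}
S_{a/q}(t)\ll e^{-ct^2}+s^{-2}.
\end{equation}
Let $\bz$ be the difference of two independent samples from $\nu^r$, and put $\mathbf n=\bz M_0$. Cauchy's inequality in the column variables gives
\[
|S_{a/q}(t)|^2\le\E\prod_{j=1}^m\Big|\widehat\nu\Big(\frac{2an_j}q+\frac{\tau_j}N\Big)\Big|,\qquad\tau_j=\frac{2tn_j}{sHN}.
\]
Each column of $M_0$ has length at most $\sigma$. By Hoeffding's inequality and the variance bound in Lemma \ref{fourier}, with probability $1-O(s^{-4})$ we have $\max|n_j|\le N\sigma\log s$ and $|\bz|^2\gg sN^2$. In that event (ii) gives $\sum\tau_j^2\gg t^2$, while $\max|\tau_j|\le2|t|s^{-1/2}\log s$. By Lemma \ref{fourier}, the product is then at most
\[
\exp\big(-c't^2(1+|t|s^{-1/2}\log s)^{-5}\big)
\]
for some $c'=c'(\varepsilon)>0$. This is at most $e^{-c't^2/32}$ if $|t|\le\sqrt s/\log s$, and is $O(s^{-4})$ in the rest of the range. This proves \eqref{dominate}.

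We now find the limit of $S_{a/q}(t)$ for fixed $t$ and $q\le K_0$. Put $y_i=(x_i-\E x_i)/N$. Then $|y_i|\le1$ and $v=\E y_i^2\gg1$. Translation invariance gives $Y=f(\by)/(sH)$.

\vskip2mm
\noindent{\it The case $q\ge3$.} Here $q_*\ge2$, so \eqref{bil2}, \eqref{exponent} and \eqref{frost2} give
\[
|S_{a/q}(t)|^2\ll e^{8\pi|t|\sqrt s}\,2^{-\varepsilon r}\to0.
\]

\vskip2mm
\noindent{\it The case $q=2$.} We have $e(f(\bx)/2)=\prod_i(-1)^{a_{i,i}x_i}$. Fix $k$, and use (v) to select $k$ indices with $a_{i,i}$ odd. By (iv), replacing these $y_i$ by zero changes $Y$ by $O(ks^{-1/5})$ in $L^1$. The modified variable is independent of the selected $x_i$. Since \eqref{frost} gives $|\widehat\nu(1/2)|\le1/2$, we obtain $|S_{1/2}(t)|\le2^{-k}+o(1)$. As $k$ is arbitrary, $S_{1/2}(t)\to0$.

\vskip2mm
\noindent{\it The case $q=1$.} Put $l_i=\sum_{j<i}a_{i,j}y_j$. Then
\[
f(\by)-v\operatorname{tr}M=\sum_{i=1}^sD_i,\qquad D_i=a_{i,i}(y_i^2-v)+2y_il_i,
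\]
and the $D_i$ are martingale differences. The sum of their conditional variances is
\[
\mathcal V=\operatorname{Var}(y_1^2)\sum_ia_{i,i}^2+4\,\E(y_1^3)\sum_ia_{i,i}l_i+4v\sum_il_i^2.
\]
By (ii) and (iii),
\[
s^2H^2\ll4v^2\|M_0\|_F^2\le\E\mathcal V\ll s^2H^2.
\]
The variance of $\sum a_{i,i}l_i$ is at most $\|U\|^2\sum a_{i,i}^2$, and that of $\sum l_i^2$ is $O(\|U^TU\|_F^2)$. Also $\E D_i^4\ll(\sum_ja_{i,j}^2)^2$. By (iii) and (iv), it follows that
\[
\operatorname{Var}\mathcal V+\sum_i\E D_i^4\ll(\|U\|^2+\|M\|^2)\|M\|_F^2\ll s^{-2/5}(sH)^4.
\]
Moreover $\E Y\ll1$ by (iii). Pass to a subsequence on which $\E Y\to\mu$ and $\E\mathcal V/(sH)^2\to\rho^2>0$. The martingale central limit theorem \cite[Corollary 3.1]{HH} applies when the sum of the fourth moments tends to zero and the sum of the conditional variances tends in probability to a constant. Applied to $D_i/(sH)$, it gives
\[
\E\,e(tY)\to e(\mu t)\,e^{-2\pi^2\rho^2t^2}.
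\]

\vskip2mm
The term $s^{-2}$ in \eqref{dominate} has integral $o(1)$ over $|t|\le K_0\sqrt s$. By dominated convergence, the left side of \eqref{contra} therefore tends along our subsequence to
\[
\int_\R e(\mu t)\,e^{-2\pi^2\rho^2t^2}dt=\frac{e^{-\mu^2/(2\rho^2)}}{\sqrt{2\pi\rho^2}}>0.
\]
This contradiction proves the lemma.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm4}}. By Lemma \ref{regular}, it suffices to treat regular $f$. Let $\A\subseteq[X]$ be nonempty, with no proper zero. Choose a progression $P\subseteq[X]$ maximizing $|\A\cap P|/|P|^\theta$, and put $N=|P|$. Comparison with $[X]$ gives
\begin{equation}\label{final}
|\A|\le N^{1-\theta}X^\theta.
\end{equation}
Identify $P$ affinely with $[N]$, and let $\nu$ be the uniform probability measure on the image of $\A\cap P$. Maximality gives \eqref{frost}.

For $i\ne j$, we have $\PP(x_i=x_j)\le N^{-\theta}$. Condition on the values of $x_i$ and $x_j$. The matrix $M_0$ has an invertible submatrix of order $r-2$ avoiding these two indices. By \eqref{bil1} and \eqref{frost2}, the conditional exponential sum is $O_f((qL)^{-\varepsilon(r-2)})$ on the Farey arcs. For large $s$ we have $\varepsilon(r-2)\ge3$, so the conditional probability that $f(\bx)=0$ is $O_f(N^{-2})$. Since there is no proper zero, it follows that
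\[
\PP(f(\bx)=0)\ll_fN^{-2-\theta}.
\]
By Lemma \ref{llt}, $N$ is bounded in terms of $f$ and $\varepsilon$. The theorem now follows from \eqref{final}.\qed

\end{document}
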